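\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\tR}{\widetilde R}
\newcommand{\cond}{\mathfrak c}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\de}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\nh}{\mathrm{nonhyp}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
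\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\title[Singularities and differentials of every genus]{Gorenstein curve singularities of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every genus, the connected families of isolated Gorenstein curve singularities correspond bijectively to the connected components of strata of abelian differentials. The stable tails of the members of a family fill out the closure of the corresponding component. All the families of genus $g$ are irreducible if and only if $g\leq4$, and we list the sixteen families of genus four.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A reduced curve singularity is Gorenstein if its dualising module is generated by a single differential. On the normalisation this differential has a pole on every branch, and the orders of these poles tie the singularity to a stratum of abelian differentials. The relevant invariants are:
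\begin{itemize}[leftmargin=0.5cm]
\item the number $b$ of branches, and the colength $\delta$ of the local ring in its normalisation;
\item the \emph{genus} $g=\delta-b+1$, which is positive unless the singularity is a node;
\item for $g\geq1$, the \emph{type} $\mu=(m_1\geq\ldots\geq m_b\geq0)$, where $m_i+2$ is the order of pole of the generator on the $i$-th branch. The entries of $\mu$ add up to $2g-2$.
\end{itemize}

Gorenstein singularities were classified by Smyth in genus one \cite{Smy}, and by Battistella in genus two \cite{Bat22} and three \cite{Bat24}. The main theorem of \cite{Bat24} says that, disregarding the branches with $m_i=0$, the singularities of genus three fall into seven families, one for each connected component of a stratum $\Hcal(\mu)$. On this evidence Battistella conjectured that, in any genus, the topological type of a Gorenstein singularity singles out a connected component of a stratum through its semistable tails, and he asked about the converse \cite[\S1.4]{Bat24}. Work in higher genus has followed three directions.
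\begin{itemize}[leftmargin=0.5cm]
\item Smoothable hyperelliptic singularities are described in \cite{BB}.
\item Chen and Yu \cite{CY} attach a smoothable Gorenstein singularity with $\Gm$-action to every holomorphic differential. They show that it does not depend on the differential for the nonvarying components: the hyperelliptic ones, and fourteen others of genus at most five. On every other component it does depend on the differential \cite{Chen}. Tasin and Viviani \cite{TV} show that every non-nodal Gorenstein singularity specialises isotrivially to one with $\Gm$-action and the same conductor.
\item Ishii \cite{Ish} proved that the spaces of all subalgebras of given colength are connected, and Bozlee used these spaces to study the connectedness of the stack of reduced curves, see \cite{Boz}. The Gorenstein condition is only open in them.
\end{itemize}
Moreover, non-smoothable Gorenstein singularities exist in every genus $g\geq11$ \cite{Ste}, so one cannot expect to reach all singularities starting from smooth curves.

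We extend Battistella's theorem to every genus, assuming neither smoothability nor a group action. Let $\Gcal(\mu)$ be the variety of Gorenstein subalgebras of type $\mu$ in $\CC[\![t_1]\!]\oplus\ldots\oplus\CC[\![t_b]\!]$. By a \emph{family} we mean a connected component of $\Gcal(\mu)$; in genus three these are the families of \cite{Bat24}. Both singularities and differentials have a \emph{class} $*\in\{\hyp,\odd,\ev,\nh\}$, defined in Section~\ref{sec:context}. The class of a singularity can be read off its semigroup of values.

\begin{mainthm}\label{thm:A}
For every $g\geq1$ and every $\mu$, the families of Gorenstein singularities of type $\mu$ are in bijection with the connected components of $\Hcal(\mu)$. Precisely, two singularities of type $\mu$ belong to the same family if and only if they have the same class, and the classes that occur are the same as for $\Hcal(\mu)$.
\end{mainthm}

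Thus for $g\geq4$ there are $p(2g-2)+p(g-1)+2$ families with all $m_i>0$, where $p$ is the partition function. The bijection is realised by stable reduction.

\begin{mainthm}\label{thm:B}
Let $\Gcal(\mu)^*$ be a family, and $\Hcal(\mu)^*$ the corresponding component.
\begin{enumerate}[label=(\roman*)]
\item The stable tails of the smoothings of the members of $\Gcal(\mu)^*$ form exactly the closure of $\Hcal(\mu)^*$ in $\oM_{g,b}$.
\item The smoothable members of $\Gcal(\mu)^*$ form a non-empty set, which is connected up to renumbering the branches.
\end{enumerate}
\end{mainthm}

Reading topological type as semigroup of values, this proves Battistella's conjecture, and gives the converse at the level of families. It also shows that the bijection survives if only smoothable singularities are allowed. The seven families of genus three are irreducible, and we determine how far this stronger property extends.

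\begin{mainthm}\label{thm:C}
All the families of genus $g$ are irreducible if and only if $g\leq4$. Up to branches with $m_i=0$, there are sixteen families of genus four, listed in Table~\ref{tab}.
\end{mainthm}

Section~\ref{sec:context} collects the definitions. In Section~\ref{sec:alg} we replace $\Gcal(\mu)$ with a projective variety, that of the $(g-2)$-planes on the intersection of an explicit quadric and cubic in $\PP^{2g-3}$, and prove Theorems~\ref{thm:A} and~\ref{thm:C}. Section~\ref{sec:smooth} contains the proof of Theorem~\ref{thm:B}. We do not attempt to decide which members of a family are smoothable. The ground field is $\CC$.

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|l|c|}
\hline
component & basis of $V$ & parameters\\
\hline\hline
$(6)^{\hyp}$ & $t_1^2,\ t_1^4,\ t_1^6$ & \\
$(6)^{\ev}$ & $t_1^3,\ t_1^5,\ t_1^6$ & \\
$(6)^{\odd}$ & $t_1^4,\ t_1^5,\ t_1^6$ & \\ \hline
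$(5,1)$ & $t_1^3+\ii t_2,\ t_1^4,\ t_1^5$ & \\ \hline
$(4,2)^{\ev}$ & $t_1^2,\ t_1^4,\ t_2^2$ & \\
$(4,2)^{\odd}$ & $t_1^3,\ t_1^4,\ t_2^2$ & \\ \hline
$(3,3)^{\hyp}$ & $t_1^j+\zeta^jt_2^j$ for $j=1,2,3$, where $\zeta=e^{\pi\ii/4}$ & \\
$(3,3)^{\nh}$ & $t_1^2+\ii t_2^2,\ t_1^3,\ t_2^3$ & \\ \hline
$(4,1^2)$ & $t_1^4,\ \alpha t_1^2+\beta(t_2+\ii t_3),\ 2\beta t_1^3-\alpha(t_2-\ii t_3)$ & $\PP^1$\\ \hline
$(3,2,1)$ & $t_1^2+\ii t_3,\ t_1^3,\ t_2^2$ & \\ \hline
$(2^3)^{\odd}$ & $t_1^2,\ t_2^2,\ t_3^2$ & \\
$(2^3)^{\ev}$ & $\alpha t_1+\beta t_2+\gamma t_3$ and its orthogonal in $\Span(t_1^2,t_2^2,t_3^2)$ & $\alpha^3+\beta^3+\gamma^3=0$\\ \hline
$(3,1^3)$ & $t_1^3,\ \alpha(t_1^2+\ii t_2)+\beta(t_3+\ii t_4),\ \beta(t_1^2-\ii t_2)-\alpha(t_3-\ii t_4)$ & $\PP^1$\\ \hline
$(2^2,1^2)$ & $t_1^2+t_2^2,\ \alpha(t_1-t_2)+\beta(t_3+\ii t_4),\ 2\beta t_1^2-\alpha(t_3-\ii t_4)$ & $\PP^1$\\ \hline
$(2,1^4)$ & $t_1^2,\ \alpha(t_2+\ii t_3)+\beta(t_4+\ii t_5),\ \beta(t_2-\ii t_3)-\alpha(t_4-\ii t_5)$ & $\PP^1$\\ \hline
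$(1^6)$ & any isotropic $3$-plane in $\Span(t_1,\ldots,t_6)$, of one ruling & $\PP^3$\\ \hline
\end{tabular}
\medskip
\caption{Normal forms in genus four. The local ring is spanned by $1$, $V$, the elements $t_i^{m_i+1}-t_1^{m_1+1}$, and the ideals $(t_i^{m_i+2})$. Any number of entries $m_i=0$ may be appended. Here $\ii^2=-1$, and orthogonality refers to the form of \S\ref{sec:normal}. Distinct parameters may give isomorphic rings.}\label{tab}
\end{table}

\section{Geometric context}\label{sec:context}

\subsection{Gorenstein singularities}

\subsubsection{Rosenlicht and Serre}
Let $R$ be a local subalgebra of colength $\delta$ in $\tR=\CC[\![t_1]\!]\oplus\ldots\oplus\CC[\![t_b]\!]$. Its dualising module $\omega_R$ consists of the meromorphic differentials $\eta$ with $\sum_i\Res_{t_i=0}(\varphi\eta)=0$ for all $\varphi\in R$. The ring $R$ is Gorenstein if and only if its conductor has colength $2\delta$ in $\tR$ \cite[Chapter IV]{Ser}. If $R$ is Gorenstein of positive genus, the conductor has order at least two on each branch, see \cite[\S1.4]{Bat24}.

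From now on we fix $g\geq1$ and $\mu=(m_1\geq\ldots\geq m_b\geq0)$ with $\sum m_i=2g-2$, and we set
\[k_i=m_i+1,\qquad \delta=g+b-1,\qquad \cond=\bigoplus_i t_i^{m_i+2}\CC[\![t_i]\!].\]
Then $\dim\tR/\cond=2\delta$. A Gorenstein singularity of type $\mu$ is a local subalgebra of $\tR$ of colength $\delta$ which contains $\cond$, but none of the monomials $t_i^{k_i}$.

\subsubsection{Ishii}
These subalgebras form a locally closed subvariety $\Gcal(\mu)$ of the Grassmannian of $\delta$-planes in $\tR/\cond$. It is the reduced scheme underlying an open part of a \emph{territory} \cite{Ish,BGS,Boz}. The connected group
\[G=\prod_i\Aut\bigl(\CC[t_i]/(t_i^{m_i+2})\bigr)\]
acts on it, and the orbits are the analytic types of singularities with numbered branches.

\subsubsection{Harris}
We define the \emph{class} of $R\in\Gcal(\mu)$ as follows.
\begin{itemize}[leftmargin=0.5cm]
\item It is $\hyp$ if $g\geq2$ and either $\mu=(2g-2,0,\ldots,0)$ and the first branch has multiplicity two, or $\mu=(g-1,g-1,0,\ldots,0)$ and the first two branches are smooth.
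\item Otherwise, if all the $m_i$ are even, it is $\odd$ or $\ev$ according to the parity of
\[\epsilon(R)=\dim R\big/\Bigl(R\cap\bigoplus_i t_i^{(m_i+2)/2}\CC[\![t_i]\!]\Bigr).\]
This is the local invariant used by Harris to count theta characteristics \cite{Har}.
\item In all the remaining cases it is $\nh$.
\end{itemize}
The class is invariant under $G$ and under renumbering branches with the same $m_i$.

\subsection{Strata of holomorphic differentials}\label{sec:KZ}
Let $\Hcal(\mu)\subseteq\Mcal_{g,b}$ be the closed locus of pointed curves $(Z;p_1,\ldots,p_b)$ such that $\sum m_ip_i$ is canonical. Such a curve has class $\hyp$ if $g\geq2$ and either $\mu=(2g-2,0,\ldots,0)$ and $h^0(2p_1)=2$, or $\mu=(g-1,g-1,0,\ldots,0)$ and $h^0(p_1+p_2)=2$. Otherwise, if all the $m_i$ are even, its class is the parity of $h^0(\sum\frac{m_i}2p_i)$. In the remaining cases its class is $\nh$. We write $\Hcal(\mu)^*$ for the locus of class $*$.

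As is customary, when speaking of components we forget the numbering of points with the same $m_i$. Points with $m_i=0$ do not affect connectedness. By Kontsevich and Zorich \cite[Theorems 1 and 2]{KZ}, the non-empty loci $\Hcal(\mu)^*$ are the connected components of $\Hcal(\mu)$, and the following classes occur:
\begin{itemize}[leftmargin=0.5cm]
\item for $g\geq4$, every class allowed by the definition;
\item for $g=3$, every class allowed by the definition except $\ev$;
\item for $g=2$ only $\hyp$, and for $g=1$ only $\odd$.
\end{itemize}
The two components labelled even in \cite{Bat24} have class $\hyp$ in this terminology.

\subsection{Stable tails}
Consider a one-parameter smoothing of a singularity of type $\mu$. After a base change and a modification over the singular point, the central fibre becomes nodal. It is then the union of the normalisation with a projective curve of genus $g$, the \emph{semistable tail}, attached at $b$ points. Stabilising this pointed curve gives a point of $\oM_{g,b}$, the \emph{stable tail} of the smoothing, cf.~\cite{Has}.

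Suppose that the smoothing is part of a projective family whose central fibre consists of $b$ copies of $\PP^1$ meeting only at the singularity, with one smooth marked point on each. Then the stable tail is the limit in $\oM_{g,b}$ of the nearby fibres.

\subsection{Lagrangian subspaces}\label{sec:lag}
In a non-degenerate quadratic space of dimension $2d>0$, a subspace $L$ is \emph{Lagrangian} if $L=L^\perp$. The Lagrangians form two disjoint irreducible projective varieties of dimension $\binom d2$, the \emph{rulings}, which are exchanged by any isometry of determinant $-1$. Two Lagrangians $L,L'$ lie in the same ruling if and only if $\dim L\cap L'\equiv d\pmod 2$. In particular, the parity of $\dim L\cap L'$ is locally constant.

\section{Algebraic classification}\label{sec:alg}

\subsection{A normal form}\label{sec:normal}
Isotropy for the residue pairing is used in a remark of \cite[\S2]{Bat24} to recover the family of type $(2,1,1)$. We make it the starting point, and normalise the generator of the dualising module to be
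\[\eta_\mu=\sum_i\frac{\de t_i}{t_i^{m_i+2}}.\]
Let $\rho(\varphi)=\sum_i\Res(\varphi\eta_\mu)$ be the sum of the coefficients of the $t_i^{k_i}$ in $\varphi$. The vector space
\[N=\Span(t_i^j : 1\leq i\leq b,\ 1\leq j\leq m_i)\]
has dimension $2g-2$ and carries the non-degenerate symmetric form $\langle x,y\rangle=\rho(xy)$. We make it into an algebra without unit by setting $t_i^{k_i}=0$ and $t_it_j=0$ for $i\neq j$. The trilinear form $\tau(x,y,z)=\langle xy,z\rangle$ is symmetric. A Lagrangian $V\subseteq N$ is a subalgebra if and only if $\tau$ vanishes on $V$. Hence
\[X=X(\mu)=\{\text{Lagrangian subalgebras of }N\}\]
is a projective variety: it parametrises the $(g-2)$-planes in $\PP(N)$ on which both $\langle x,x\rangle$ and $\tau(x,x,x)$ vanish. It does not change when zeroes are appended to $\mu$. The finite group $\Gamma\subset G$ of substitutions $t_i\mapsto\xi_it_i$ with $\xi_i^{k_i}=1$ acts on $X$. For $V\in X$ we set
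\[R_V=\CC\oplus V\oplus S\oplus\cond\subseteq\tR,\qquad\text{where }S=\Span(t_i^{k_i}-t_1^{k_1}).\]
By the class of $V$ we mean that of $R_V$.

\begin{prop}\label{prop:normal}
The map $V\mapsto R_V$ identifies $X$ with $\{R\in\Gcal(\mu):\eta_\mu\in\omega_R\}$, and $\eta_\mu$ generates $\omega_{R_V}$. Every $G$-orbit in $\Gcal(\mu)$ meets $X$. The connected (resp.\ irreducible) components of $\Gcal(\mu)$ correspond bijectively to the $\Gamma$-orbits of connected (resp.\ irreducible) components of $X$.
\end{prop}

\begin{proof}
The form $\rho(\varphi\psi)$ is non-degenerate on $\tR/\cond$. If $R\in\Gcal(\mu)$ and $\eta_\mu\in\omega_R$, then $R/\cond$ is isotropic of dimension $\delta$, hence Lagrangian. This says that $\omega_R=R\eta_\mu$. Since $R$ is local and killed by $\rho$, we have $R/\cond\subseteq\CC\oplus N\oplus S$. The subspace $S$ is orthogonal to the right-hand side, so $S\subseteq R$. Thus $R=\CC\oplus V\oplus S\oplus\cond$ with $V\subseteq N$ isotropic of dimension $g-1$.

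For any isotropic $V$, the products of $x,y\in V$ computed in $\tR$ and in $N$ differ by an element of $S\oplus\cond$. So $\CC\oplus V\oplus S\oplus\cond$ is a ring exactly when $V$ is a subalgebra of $N$. It contains no $t_i^{k_i}$, and it is killed by $\rho$. The first assertion follows.

Residues identify the dual of $\tR/\cond$ with the space of polar parts of differentials of order at most $m_i+2$ on the $i$-th branch. Let $P$ be the set of those with order exactly $m_i+2$ and residue zero on every branch. On the $i$-th branch an element of $P$ is $-\de x_i/k_i$, where $x_i$ has a pole of order $k_i$. Taking $x_i^{-1/k_i}$ as a coordinate, we see that $G$ acts transitively on $P$. A coordinate $u_i$ satisfies $u_i^{-k_i}-t_i^{-k_i}\in\CC[\![t_i]\!]$ if and only if $u_i\equiv\xi_it_i\pmod{t_i^{k_i+1}}$ with $\xi_i^{k_i}=1$. So the stabiliser of $\eta_\mu$ is $\Gamma$, and
\[\widetilde\Gcal=\{(R,\eta)\in\Gcal(\mu)\times P:\eta\in\omega_R\}\simeq(G\times X)/\Gamma.\]
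As $G$ is irreducible, the components of $\widetilde\Gcal$ are the $\Gamma$-orbits of components of $X$, in either sense of the word.

Finally, for $R\in\Gcal(\mu)$ the polar parts of $\omega_R$ form a space of dimension $\delta$. Their residues sum to zero, and this space contains all the logarithmic differentials whose residues sum to zero. The polar parts without residues therefore form a vector bundle of rank $\delta-(b-1)=g$ on $\Gcal(\mu)$, in which $\widetilde\Gcal$ is open. Because $t_i^{k_i}\notin R$, every fibre contains an element with a pole of order $m_i+2$ on the $i$-th branch. So $\widetilde\Gcal$ meets every fibre, and $\widetilde\Gcal$ and $\Gcal(\mu)$ have the same components.
\end{proof}

\subsection{Weights}
Give $t_i^j$ the weight $j/k_i$. Then $N=\bigoplus_{0<w<1}N_w$, and we write $N_{>1/2}$ and so on for partial sums. The forms $\langle\,,\rangle$ and $\tau$ vanish on homogeneous elements unless their weights add up to $1$. We record two facts for repeated use.
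\begin{itemize}[leftmargin=0.5cm]
\item A graded Lagrangian $V$ satisfies $V_{1-w}=N_{1-w}\cap V_w^\perp$, so it is determined by $V_{\leq1/2}$.
\item If $0\neq f\in N_a$, then $f^j\neq0$ whenever $ja<1$.
\end{itemize}

Put $\ell=\operatorname{lcm}(k_i)$, and let $\lambda\in\Gm$ act on $N_w$ by $\lambda^{\ell w}$. This action preserves $X$. As $X$ is projective, every $V\in X$ has two graded limits in its own connected component:
\[V^-=\lim_{\lambda\to0}\lambda\cdot V,\qquad V^+=\lim_{\lambda\to\infty}\lambda\cdot V.\]
They are spanned by the terms of lowest, respectively highest, weight of the elements of $V$. A specialisation like that of $V$ to $V^-$ appears in \cite{TV}; here we shall need both limits. For graded $V$ let $|V|=\sum_ww\dim V_w$. The numbers $|V^\pm|$ are the extreme weights occurring in the Pl\"ucker vector of $V$, so
\begin{equation}\label{eq:weight}
|V^+|>|V^-|\qquad\text{unless $V$ is graded.}
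\end{equation}

\subsection{The class is locally constant}
If $V\in X$ contains an element of order one on the $i$-th branch, its first $m_i$ powers are independent. Therefore
\begin{equation}\label{eq:smooth}
\text{if $m_i\geq g$, the coefficient of $t_i$ vanishes on $V$.}
\end{equation}
For the two types that allow the class $\hyp$ we set
\begin{equation}\label{eq:hyp}
\begin{aligned}
f&=t_1^2, & a&=\tfrac2{2g-1} &&\text{if }\mu=(2g-2,0,\ldots,0),\\
f&=t_1+\zeta t_2,\ \ \zeta^g=-1,\quad & a&=\tfrac1g &&\text{if }\mu=(g-1,g-1,0,\ldots,0).
\end{aligned}
\end{equation}
In both cases $f$ has weight $a$, and $F=\Span(f,\ldots,f^{g-1})$ is a Lagrangian subalgebra.

\begin{lem}\label{lem:hyp}
The points of $X$ of class $\hyp$ are exactly the subalgebras $F$ given by \eqref{eq:hyp}. They form a single $\Gamma$-orbit $X_\hyp$, which is open and closed in $X$. The class is locally constant on $X$.
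\end{lem}

\begin{proof}
By \eqref{eq:smooth}, in the first case the class is $\hyp$ if and only if the coefficient of $t_1^2$ does not vanish on $V$. In the second case it is $\hyp$ if and only if neither the coefficient of $t_1$ nor that of $t_2$ vanishes on $V$. These conditions are open. When they hold, $V$ contains an element $f'$ with lowest term $t_1^2$, respectively $t_1+\zeta t_2$ with $\zeta\neq0$. In the latter case $0=\langle f'^{\,g-1},f'\rangle=1+\zeta^g$. So the lowest term of $f'$ is an $f$ as in \eqref{eq:hyp}.

After subtracting from $f'$ a combination of its higher powers, either $f'=f$, or the lowest term $h$ of $f'-f$ does not belong to $F=F^\perp$. In the second case $\langle f^j,h\rangle\neq0$ for some $j$, and comparing weights gives
\[\langle f'^{\,j},f'\rangle=(j+1)\langle f^j,h\rangle\neq0,\]
which is absurd. Hence $f\in V$ and $V=F$. The group $\Gamma$ permutes the values of $\zeta$ transitively, and a finite set is closed.

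If all the $m_i$ are even, then $N_{1/2}=0$, so $N_{>1/2}$ is Lagrangian. The parity of
\begin{equation}\label{eq:parity}
\epsilon(R_V)=1+\dim V/(V\cap N_{>1/2})=g-\dim(V\cap N_{>1/2})
\end{equation}
is thus locally constant by \S\ref{sec:lag}.
\end{proof}

\subsection{Raising the weight}
Assume $g\geq2$, and let $V\in X$ be graded. Let $a$ be its lowest weight, choose $0\neq f\in V_a$, and let $F\subseteq V$ be the span of the powers of $f$. We call $V$ \emph{terminal} if
\[V_w=F_w\qquad\text{for all }w<1-a.\]
This does not depend on $f$: it is automatic if $a\geq\frac12$, and otherwise it forces $\dim V_a=1$.

The next proposition is the main step. For one branch, graded points of $X$ are symmetric numerical semigroups, and trading a small generator for its mirror image is the operation behind the tree of Blanco and Rosales \cite{BR}. One such trade changes the parity. The first half of the proof performs two at once, and does so continuously.

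\begin{prop}\label{prop:raise}
If $V\in X$ is graded and not terminal, there is a point $V'\in X$, not graded, with $(V')^-=V$.
\end{prop}

\begin{proof}
Let $c$ be the smallest weight such that $V_c\neq F_c$. Then $a\leq c<1-a$, and in particular $a<\frac12$.

\smallskip
\emph{Case $c\leq\frac12$.} Choose $e\in V_c\setminus F_c$. The subspace $V^2$ spanned by products vanishes in weight $a$. In weight $c$ it is contained in $F_c$, by minimality of $c$. So we can write $V=U\oplus\CC f\oplus\CC e$, with $U$ graded and $V^2\subseteq U$. Choose $f^*\in N_{1-a}$ and $e^*\in N_{1-c}$ orthogonal to $U$, such that
\[\langle f,f^*\rangle=\langle e,e^*\rangle=1,\qquad\langle e,f^*\rangle=\langle f,e^*\rangle=0.\]
For weight reasons $\langle f^*,f^*\rangle=\langle f^*,e^*\rangle=0$, and also $\langle e^*,e^*\rangle=0$ if $c<\frac12$. If $c=\frac12$, we achieve the last equality by adding a multiple of $e$ to $e^*$. Then
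\[V'=U\oplus\CC(f+e^*)\oplus\CC(e-f^*)\]
is isotropic. Since $a+c<1$, the lowest terms of the last two generators are $f$ and $e$. So $V'$ is Lagrangian and $(V')^-=V$. Since $e^*\notin V$, we have $V'\neq V$, and $V'$ is not graded.

The form $\tau$ vanishes on all of $V+\CC f^*+\CC e^*$. Indeed, if two arguments lie in $V$, their product lies in $U$, which is orthogonal to this space. If two arguments are among $f^*,e^*$, the total weight exceeds $1$. Thus $V'\in X$.

\smallskip
\emph{Case $c>\frac12$.} Now $a<1-c<\frac12$. From $F_c\subsetneq V_c$ we get an element $h\in N_{1-c}$ which is orthogonal to $F$ and does not belong to $V$. We look for
\[f'=f+h+\sum_{j\geq1,\ ja<c}h_j,\qquad h_j\in N_{1-ja},\]
such that $\langle f'^{\,j},f'\rangle=0$ for every $j\geq1$. Expand this expression as a sum of terms with $j+1$ homogeneous factors. The term $\langle f^j,f\rangle$ vanishes, and every other term has weight at least $ja+1-c$. So the equation is automatic for $ja>c$. For $ja=c$ it reads $(j+1)\langle f^j,h\rangle=0$, which holds. For $ja<c$ it reads
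\[(j+1)\langle f^j,h_j\rangle+\bigl(\text{terms involving only $f$, $h$ and the $h_i$ with $i>j$}\bigr)=0.\]
As $f^j\neq0$, these equations can be solved by descending induction on $j$. The powers of $f'$ are then mutually orthogonal. Define
\[F'=\Span\bigl(f'^{\,j}:j\geq1,\ ja\leq\tfrac12\bigr),\qquad V'=F'\oplus\bigl(N_{>1/2}\cap F'^\perp\bigr).\]
The sum is direct because $f'^{\,j}$ has lowest term $f^j$, and $V'$ is isotropic. The powers with $ja<\frac12$ impose independent conditions on $N_{>1/2}$, and a power with $ja=\frac12$ imposes none. Using $F_{1/2}=V_{1/2}$ we find
\[\dim V'=\dim N_{>1/2}+\dim V_{1/2}=g-1,\]
so $V'$ is Lagrangian.

All the powers of $f'$ belong to $V'$, since those with $ja>\frac12$ lie in $N_{>1/2}\cap F'^\perp$. Hence $\tau$ vanishes on $V'$ when two arguments are in $F'$. When two arguments are in $N_{>1/2}$ it vanishes for weight reasons. Thus $V'\in X$. The graded Lagrangians $(V')^-$ and $V$ both coincide with $F$ in weights $\leq\frac12$, so they are equal. Finally $f'\notin V$, because its component $h$ is not in $V$. So $V'$ is not graded.
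\end{proof}

\subsection{Terminal subalgebras}
Besides $X_\hyp$, we need two more subsets of $X$.
\begin{itemize}[leftmargin=0.5cm]
\item Let $X_0$ be the set of subspaces $L\oplus N_{>1/2}$, with $L\subseteq N_{1/2}$ Lagrangian. They are subalgebras for weight reasons. If all the $m_i$ are even, $X_0$ is a point. Otherwise it has two connected components. For $m_i$ odd, multiplying $t_i$ by a primitive $k_i$-th root of unity induces a reflection of $N_{1/2}$, which exchanges them.
\item Suppose that all the $m_i$ are even and $g\geq2$. The largest weight below $\frac12$ is $a_0=m_1/2k_1\geq\frac13$. Let $X_1$ be the set of Lagrangians
\[\CC f\oplus(N_{>1/2}\cap f^\perp),\qquad 0\neq f\in N_{a_0},\quad\tau(f,f,f)=0.\]
They are subalgebras, since $N_{>1/2}=N_{\geq1-a_0}$. If $m_1>2$ the condition on $f$ is automatic, and $X_1\simeq\PP(N_{a_0})$. If $m_1=2$, then $X_1$ is the Fermat cubic in $\PP^{g-2}$. This is empty for $g=2$, a $\Gamma$-orbit of three points for $g=3$, and irreducible for $g\geq4$.
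\end{itemize}
We take $X_1$ and $X_\hyp$ to be empty when they are not defined. In all cases, $\Gamma$ permutes the connected components of each of $X_0$, $X_1$, $X_\hyp$ transitively.

\begin{prop}\label{prop:terminal}
Every terminal $V$ belongs to $X_0\cup X_1\cup X_\hyp$.
\end{prop}

\begin{proof}
If $a\geq\frac12$, then $V\in X_0$. So let $a<\frac12$. Write $N'$ for the sum of the $N_w$ with $a<w<1-a$. The intersection $V\cap N'$ is Lagrangian in $N'$, and it has as a basis the $f^j$ with $j\geq2$ and $ja<1-a$.

If $\frac13\leq a<\frac12$ there is no such $j$, so $N'=0$. Then all the $m_i$ are even, $a=a_0$, and $V_{\leq1/2}=\CC f$. Hence $V\in X_1$.

Suppose $a<\frac13$, and put $x=1/a>3$. Counting the exponents $j$ gives
\begin{equation}\label{eq:count}
\dim N'=2(\lceil x\rceil-3)<2(x-2).
\end{equation}
Each branch with $m_i>0$ contributes to $N'$ at least the monomial $t_i^{\lfloor k_i/2\rfloor}$, whose weight is in $[\frac13,\frac12]$. A branch on which $f$ is a non-zero multiple of $t_i^e$ has $k_i=ex$, and contributes exactly
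\[k_i-2e-1=e(x-2)-1\]
monomials. Since $x-2>1$, \eqref{eq:count} rules out $e\geq3$.

If $e=2$ for some branch, then $2x$ is an integer and $2x-5\geq2(\lceil x\rceil-3)$. So this branch accounts for all of $N'$. Thus $\mu=(2g-2,0,\ldots,0)$ and $t_1^2\in V$.

Otherwise $e=1$ wherever $f$ is non-zero, and $x$ is an integer. Each of these branches contributes $x-3$ monomials, out of a total of $2(x-3)$. There must be at least two of them, because $\langle f^{x-1},f\rangle=0$. So there are exactly two, and all the other $m_i$ vanish. Thus $\mu=(g-1,g-1,0,\ldots,0)$ and the first two branches are smooth. In both cases $V\in X_\hyp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $g=1$ the variety $X$ is a point, of class $\odd$. Let $g\geq2$. Each connected component of $X$ contains graded points; choose one with $|V|$ maximal. It is terminal, for otherwise Proposition~\ref{prop:raise} and \eqref{eq:weight} would give a graded point $(V')^+$ of larger weight in the same component. By Proposition~\ref{prop:terminal}, every component therefore meets $X_0$, $X_1$ or $X_\hyp$. Each of these three sets is connected modulo $\Gamma$, and the class is locally constant and $\Gamma$-invariant. It remains to compare their classes.

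For $g\geq4$ the weight $a$ in \eqref{eq:hyp} is smaller than $\frac13$, so $X_\hyp$ is disjoint from $X_0$ and $X_1$. By \eqref{eq:parity}, if all the $m_i$ are even then $X_0$ has class $\odd$ and $X_1\neq\emptyset$ has class $\ev$. Otherwise $X_0$ has class $\nh$. For $g=3$ we have $X_1=X_\hyp$, and $X_0$ has class $\odd$ or $\nh$. For $g=2$ we have $X_0=X_\hyp$ and $X_1=\emptyset$.

So the $\Gamma$-orbits of connected components of $X$ are distinguished by their class, and the classes that occur are those of \S\ref{sec:KZ}. We conclude by Proposition~\ref{prop:normal}.
\end{proof}

\subsection{Irreducibility}
We now prove Theorem~\ref{thm:C}, omitting the entries $m_i=0$ from the notation. Let $x_j$ and $x_j'$ denote the coefficients of $t_1^j$ and $t_2^j$, as linear forms on $N$, and let $\kappa(x)=\tau(x,x,x)$. Branches with $m_i=1$ do not contribute to $\kappa$. A linear form $\langle\,\cdot\,,v\rangle$ vanishes on a Lagrangian $V$ if and only if $v\in V$. In particular, it cannot vanish on $V$ if $\langle v,v\rangle\neq0$.

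If $I\subseteq N$ is isotropic and $\kappa$ vanishes on $I^\perp$, then all the Lagrangians containing $I$ belong to $X$. They form a subvariety $Y(I)$, isomorphic to the variety of Lagrangians of $I^\perp/I$. We go through the types of genus $2\leq g\leq4$; the list includes some infinite series.

\begin{enumerate}[label=(\alph*),leftmargin=0.8cm]
\item $(1,\ldots,1)$. Here $\kappa=0$ and $X=Y(0)$.
\item $(2,1,\ldots,1)$. Here $\kappa=x_1^3$ and $X=Y(t_1^2)$.
\item $(3,1,\ldots,1)$. Here $\kappa=3x_1^2x_2$. The form $x_2$ cannot vanish on $V$, because $\langle t_1^2,t_1^2\rangle=1$. So $X=Y(t_1^3)$.
\item $(2,2,1,\ldots,1)$. Here $\kappa=x_1^3+x_1'^3$, and one of its linear factors vanishes on $V$. So $X=\Gamma\cdot Y(t_1^2+t_2^2)$.
\item $(3,2,1)$. Here $\kappa=3x_1^2x_2+x_1'^3$. If $x_1\neq0$ on $V$, unique factorisation gives $x_1'=\nu x_1$ and $3x_2+\nu^3x_1=0$ on $V$ for some $\nu\in\CC$. This is impossible, as $3t_1^2+\nu^3t_1^3$ is not isotropic. So $X=Y(t_1^3,t_2^2)$.
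\item $(4)$, $(4,1,1)$, $(4,2)$, $(5,1)$. By \eqref{eq:smooth}, $x_1=0$ on $V$. On this hyperplane $\kappa$ equals $0$, $0$, $x_1'^3$, $x_2^3$ respectively. So $X$ equals $Y(t_1^4)$, $Y(t_1^4)$, $Y(t_1^4,t_2^2)$, $Y(t_1^4,t_1^5)$ respectively.
\item $(6)$. Again $x_1=0$. Either $x_2\neq0$ on $V$, and then $V\in X_\hyp$, or $V\in Y(t_1^5,t_1^6)$.
\item $(2,2,2)$. The image of $V$ in $N/N_{2/3}$ is a linear subspace of the cone over a smooth plane cubic, so it has dimension at most one. If it is zero, $V\in X_0$. If it is spanned by $f\in N_{1/3}$, then $V\cap N_{2/3}=f^\perp\cap N_{2/3}$, and $f+h\in V$ for some $h\in N_{2/3}$. Isotropy gives $\langle f,h\rangle=0$, so $h\in V$ and $V\in X_1$. Thus $X=X_0\sqcup X_1$.
\item $(3,3,1,\ldots,1)$. Here $\kappa=3(x_1^2x_2+x_1'^2x_2')$, and neither $x_2$ nor $x_2'$ vanishes on $V$. So either $x_1=x_1'=0$ on $V$, or both are non-zero. In the latter case unique factorisation gives $x_1'=\zeta x_1$ and $x_2+\zeta^2x_2'=0$ on $V$, and isotropy forces $\zeta^4=-1$. Hence
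\[X=Y(t_1^3,t_2^3)\cup\bigcup_{\zeta^4=-1}Y(t_1^2+\zeta^2t_2^2,\ t_2^3-\zeta t_1^3).\]
For $g=4$ this is $Y(t_1^3,t_2^3)\sqcup X_\hyp$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For $g=1$ the variety $X$ is a point. For $2\leq g\leq4$, the list shows that $X$ is the union of $X_\hyp$ with the $\Gamma$-translates of a single $Y(I)$, except in case (h), where it is a point and an irreducible curve.

If all the $m_i$ are even, this $Y(I)$ is a point or consists of two points of different class. If some $m_i$ is odd, take the last such $i$ and multiply $t_i$ by a primitive $k_i$-th root of unity. This element of $\Gamma$ preserves $I$ and has determinant $-1$, so it exchanges the two rulings of $Y(I)$. In every case $\Gamma$ acts transitively on the irreducible components of $X$ of a given class. By Proposition~\ref{prop:normal} every family is irreducible. Table~\ref{tab} parametrises one component of each class for $g=4$.

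For $g\geq5$, take $\mu=(3,3,1^{2g-8})$. By Theorem~\ref{thm:A} there is only one family. All the pieces of $X$ in (i) have pure dimension $\binom{g-3}2$, and the first one meets each of the others in the smaller dimension $\binom{g-4}2$. So $X$ has irreducible components along which the first two branches are singular, and others along which they are generically smooth. Neither $\Gamma$ nor a renumbering of the branches can exchange the two kinds. The family is therefore reducible.
\end{proof}

\section{Smoothings and their tails}\label{sec:smooth}

For $V\in X$, let $C_V$ be the projective curve obtained from $b$ copies of $\PP^1$, with coordinates $t_i$, by forming the singularity $R_V$ at the origins. It has arithmetic genus $g$, and $\eta_\mu$ is a section of its dualising bundle with divisor $\sum m_i\infty_i$.

\subsection{Framed families}
Let $\Delta$ be a disc with coordinate $s$, which we shrink whenever necessary. A \emph{framed family} consists of:
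\begin{itemize}[leftmargin=0.5cm]
\item a proper flat family $\Ccal\to\Delta$ of connected reduced Gorenstein curves of genus $g$, smooth over $s\neq0$;
\item disjoint sections $\infty_1,\ldots,\infty_b$ in the smooth locus, with relatively ample sum;
\item a section $\eta$ of $\omega_{\Ccal/\Delta}$ with divisor $D=\sum m_i\infty_i$;
\item a fibre coordinate $1/y_i$ vanishing along $\infty_i$, in which $\eta=\de y_i/y_i^{m_i+2}$.
\end{itemize}
The fibres over $s\neq0$ belong to $\Hcal(\mu)$. Conversely, every small holomorphic disc in $\Hcal(\mu)$ can be framed: one obtains $y_i$ by extracting a root of a primitive of $\eta$.

The space $H^0(\Ccal_s,D)$ has dimension $g$ for all $s$. Taking polar parts of its elements, and renaming $y_i$ as $t_i$, we obtain a subspace $W(s)\subseteq N$ of dimension $g-1$ which varies holomorphically. The residue theorem applied to $\varphi\psi\eta$, for $\varphi,\psi\in H^0(\Ccal_s,D)$, shows that $W(s)$ is Lagrangian. It need not be a subalgebra. If $\Ccal_0=C_V$ with $y_i=t_i$, then $W(0)=V$.

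\begin{lem}\label{lem:cap}
Every one-parameter smoothing of $R_V$ extends to a framed family with central fibre $C_V$, on which $y_i=t_i$.
\end{lem}

\begin{proof}
Lift $\eta_\mu$ to a generator $\eta$ of the relative dualising sheaf near the singular point. The differentials $\de t_j/t_j-\de t_1/t_1$, for $j=2,\ldots,b$, belong to $\omega_{R_V}$, so they are the restrictions of $\varphi_j\eta$ for some functions $\varphi_j$ on the total space. Choose a Milnor representative of the smoothing on which all of these are defined. Near its boundary it is a family of $b$ annuli.

The periods of $\eta$ around these annuli are holomorphic in $s$. They vanish at $s=0$, and they sum to zero by Stokes' theorem. The periods of the $\varphi_j\eta$ around the last $b-1$ annuli form an invertible matrix near $s=0$. Replacing $\eta$ with $(1-\sum u_j(s)\varphi_j)\eta$, for suitable holomorphic $u_j$ with $u_j(0)=0$, we may assume that all $b$ periods of $\eta$ vanish.

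On the $i$-th annulus we then have $\eta=-\de x_i/k_i$, where $x_i$ is holomorphic and restricts to $t_i^{-k_i}$ at $s=0$. After shrinking we can write $x_i=y_i^{-k_i}$, where $y_i$ is a fibre coordinate restricting to $t_i$. Cut the family along a circle $|y_i|=r$, and glue in the disc $\{|y_i|\geq r\}\subset\PP^1$. The differential $\eta=\de y_i/y_i^{m_i+2}$ extends over this disc, with a zero of order $m_i$ at infinity.
\end{proof}

\begin{lem}\label{lem:class}
In a framed family as in Lemma~\ref{lem:cap}, the nearby fibres have the same class as $V$.
\end{lem}

\begin{proof}
We first deal with the class $\hyp$. Let $\mu$ and $a$ be as in \eqref{eq:hyp}, and let $E=2\infty_1$, respectively $E=\infty_1+\infty_2$. Then $D=(g-1)E$, and
\[h^0(\Ccal_s,E)=1+\dim\bigl(W(s)\cap N_{\leq a}\bigr).\]
If the nearby fibres have class $\hyp$, then $V\cap N_{\leq a}\neq0$ by semicontinuity. In the first case this gives $t_1^2\in V$, by \eqref{eq:smooth}. In the second, $V$ contains a non-zero $\alpha t_1+\beta t_2$; since $\alpha^g+\beta^g=0$, both coefficients are non-zero. So $V$ has class $\hyp$.

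Conversely, let $V=\Span(f,\ldots,f^{g-1})$ with $f$ as in \eqref{eq:hyp}, and choose a graded complement $V^c$ in $N$. There is a holomorphic family $\varphi_s\in H^0(\Ccal_s,D)$, with $\varphi_0=f$, whose polar part lies in $f+V^c$. Let $h(s)$ be the component of this polar part in $N_{>a}$. Suppose it does not vanish identically, and write
\[h(s)=s^eh_0+O(s^{e+1}),\qquad e\geq1,\quad0\neq h_0\in V^c\cap N_{>a}.\]
Near the sections we have $\varphi_s=\psi_s+h(s)$, where the poles of $\psi_s$ are bounded by $E$. For $1\leq j\leq g-2$, the differential $\psi_s^{j+1}\eta$ is regular there. The residues of $\varphi_s^{j+1}\eta$ sum to zero, and the coefficient of $s^e$ in this identity gives
\[(j+1)\langle f^j,h_0\rangle=0.\]
We also have $\langle f^{g-1},h_0\rangle=0$, because $h_0\in N_{>a}$ and $ga\geq1$. Thus $h_0\in V^\perp=V$, a contradiction. So $\varphi_s$ is a non-constant element of $H^0(\Ccal_s,E)$, and the nearby fibres have class $\hyp$.

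For the parity we follow Mumford's argument \cite{Mum}. If all the $m_i$ are even,
\[h^0(\Ccal_s,D/2)=1+\dim\bigl(W(s)\cap N_{<1/2}\bigr)\]
has constant parity by \S\ref{sec:lag}. As $N_{<1/2}$ and $N_{>1/2}$ are complementary Lagrangians,
\[\dim(V\cap N_{<1/2})+\dim(V\cap N_{>1/2})\equiv g-1\pmod2.\]
By \eqref{eq:parity}, the constant parity is that of $\epsilon(R_V)$.
\end{proof}

\subsection{From differentials to singularities}
For a constant family, the following lemma recovers the construction of Chen and Yu \cite[\S2]{CY}. We need it for moving curves too, where the limit may fail to be graded.

\begin{lem}\label{lem:zoom}
Let $\Ccal\to\Delta$ be a framed family, and $\lambda(s)$ a non-zero holomorphic function with $\lambda(0)=0$. Then
\[V=\lim_{s\to0}\lambda(s)^{-1}\cdot W(s)\]
belongs to $X$. Moreover, there is a flat projective family of pointed curves with central fibre $(C_V;\infty_1,\ldots,\infty_b)$, which is isomorphic to $\Ccal$ over $s\neq0$.
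\end{lem}

\begin{proof}
Regard $\Ccal$ as a projective scheme over $O=\CC\{s\}$, and let $K$ be the fraction field of $O$. Put $z_i=\lambda^{\ell/k_i}y_i$. Then $\eta=\lambda^\ell\,\de z_i/z_i^{m_i+2}$, and $\lambda^{-1}\cdot W$ is the space of polar parts of $H^0(D)$ written in the $z_i$. Let $B_d=H^0(\Ccal,d\sum\infty_i)$. Let $M_d\subseteq B_d\otimes K$ consist of the functions whose Laurent expansions in all the $z_i^{-1}$ have coefficients in $O$.

\smallskip
\emph{Claim: if the polar $z$-coefficients of $\varphi\in B_d\otimes K$ lie in $O$, then for some $\gamma\in K$ all the other $z$-coefficients of $\varphi-\gamma$ lie in $sO$.}

We may assume that $\varphi$ is not constant. Write $\varphi=\gamma+s^e\varphi_0$, where $\gamma\in K$ and $\varphi_0\in B_d$ is not constant on $\Ccal_0$. Since $\Ccal_0$ is connected and reduced, some polar $y$-coefficient of $\varphi_0$ is a unit. The polar $y$-coefficients of $\varphi$ lie in $\lambda O$, so $e\geq1$. The non-polar $z$-coefficients of $\varphi_0$ are its $y$-coefficients multiplied by non-negative powers of $\lambda$. This proves the claim.

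\smallskip
It follows that $M_d/O$ is identified with the lattice of all those polar parts of elements of $B_d\otimes K$ that have $z$-coefficients in $O$. So $M_d$ is free, of rank $bd+1-g$ for $d\gg0$. It also follows that reduction modulo $s$ embeds $M_d/sM_d$ in $\bigoplus_i\CC[z_i]$, as a space $A_d$ of polynomials of degree at most $d$ with equal constant terms. For $d\gg0$ it has codimension $\delta$ among all polynomials of degree at most $d$. Hence $A=\bigcup_dA_d$ is a subalgebra of codimension at most $\delta$.

Rename $z_i$ as $t_i$. The residue theorem for $\varphi\eta$ gives $\rho(A)=0$. So the image of $A$ in $\tR/\cond$ is isotropic, and has codimension at least $\delta$. Therefore this image is Lagrangian, $A$ has codimension exactly $\delta$ and contains all the polynomials in $\cond$, and $A_d$ is the whole part of degree at most $d$ of $A$ for $d\gg0$. By Proposition~\ref{prop:normal}, $A$ is the coordinate ring of $C_{V'}\setminus\{\infty_i\}$ for some $V'\in X$. By construction $V\subseteq A\cap N=V'$, so $V=V'$.

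Fix $d\gg0$. The graded $O$-algebra $\bigoplus_{j\geq0}M_{jd}$ is flat, and its reduction modulo $s$ is the section ring of $(C_V,d\sum\infty_i)$. It is finitely generated by Nakayama's lemma. Its $\Proj$ is the required family, and the sections are given by taking leading coefficients at the $\infty_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $X^*\subseteq X$ be the locus of class $*$. By Proposition~\ref{prop:normal} it suffices to consider the singularities $R_V$ with $V\in X^*$.

\subsubsection*{Tails}
Let $T\subseteq\oM_{g,b}$ be the set of their stable tails. By Lemmas~\ref{lem:cap} and~\ref{lem:class}, $T$ is contained in the closure of $\Hcal(\mu)^*$.

Given $Z\in\Hcal(\mu)^*$, apply Lemma~\ref{lem:zoom} to the constant family with $\lambda=s$. We obtain $V\in X$ and a smoothing of $R_V$ with tail $Z$. The loci of the different classes are closed and disjoint in $\Mcal_{g,b}$, so the previous paragraph shows that $V$ has class $*$. Thus $T\supseteq\Hcal(\mu)^*$.

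It remains to see that $T$ is closed. The curves $C_V$ form a flat projective family over the compact space $X^*$. Locally on $X^*$ we embed it by a fixed large multiple of $\sum\infty_i$. This gives a compact subset $Q$ of a Hilbert scheme $H$ of pointed curves, whose points represent exactly the curves $C_V$ with $V\in X^*$. Let $\Xi\subseteq H\times\overline M_{g,b}$ be the closure of the graph of the map to the coarse moduli space, defined on the locus of smooth curves with distinct markings. For $q\in Q$, the pair $(q,Z)$ belongs to $\Xi$ if and only if $Z$ is the stable limit of a one-parameter smoothing of the curve $q$. One direction is the curve selection lemma. The other holds because the embedding extends to every deformation, the polarisation having no $H^1$. By Lemma~\ref{lem:cap}, $T$ is then the projection of the compact set $\Xi\cap(Q\times\overline M_{g,b})$. This proves (i).

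\subsubsection*{The smoothable locus}
Let $X^\sm$ be the set of $V\in X$ with $R_V$ smoothable. It is invariant under $\Gm$, under $\Gamma$ and under renumbering, and it meets $X^*$ by (i).

Take any framed family, and consider the meromorphic map
\[(s,\lambda)\mapsto\lambda^{-1}\cdot W(s)\]
from $\Delta\times\CC$ to the Grassmannian of $N$. The closure of its graph is proper and bimeromorphic over the smooth surface $\Delta\times\CC$, so it has connected fibres. The part lying over $\Delta\times\{0\}$ is therefore connected; let $\Sigma$ be its image in the Grassmannian. Every point of $\Sigma$ is a limit along a holomorphic arc $(s(u),\lambda(u))$, with $\lambda(0)=0$ and $s(u)\lambda(u)\neq0$ for $u\neq0$. Applying Lemma~\ref{lem:zoom} to the family pulled back along $s(u)$, we get $\Sigma\subseteq X^\sm$. On the other hand, $\Sigma$ contains $W(s)^+=\lim_{\lambda\to\infty}\lambda\cdot W(s)$ for every $s$. Hence \emph{all the $W(s)^+$ lie in one connected component of $X^\sm$}.

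For a point of $\Hcal(\mu)$, a change of framing alters $W$ by elements of $\Gm$ and $\Gamma$, so $W^+$ is well defined up to $\Gamma$. Up to renumbering, any two points of $\Hcal(\mu)^*$ are joined by a chain of small holomorphic discs. So all the corresponding $W^+$ lie in a single component of $X^\sm$, up to $\Gamma$ and renumbering.

Now let $V\in X^\sm\cap X^*$, and extend a smoothing to a framed family by Lemma~\ref{lem:cap}. The nearby fibres lie in $\Hcal(\mu)^*$ by Lemma~\ref{lem:class}. So $V^+=W(0)^+$ lies in that same component, and so does $V$, which is joined to $V^+$ by its $\Gm$-orbit. Since $G$ is connected and contains $\Gamma$, this proves (ii).\qed

\begin{rem}
If a family consists of a single analytic type, Theorem~\ref{thm:B} says that the variety of stable tails of that singularity is the Deligne--Mumford closure of a component of a stratum. A statement of this kind was suggested by Viviani, see the footnote in \cite[\S1.4]{Bat24}. It applies, for instance, to the ten rows of Table~\ref{tab} without parameters, with any number of additional branches with $m_i=0$.
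\end{rem}

We end with a Gorenstein counterpart of Bozlee's theorem that the stack of all reduced curves of given genus is connected, see \cite{Boz}.

\begin{cor}
The stack of connected, reduced, Gorenstein projective curves of any given arithmetic genus is connected.
\end{cor}

\begin{proof}
Take such a curve, and fix its normalisation and conductor. Letting each non-nodal singularity vary in its family gives a flat family of Gorenstein curves over a connected base. By Theorem~\ref{thm:B}, it has a member all of whose singularities are smoothable. A reduced curve has no local-to-global obstructions to deformation, so this member is smoothable. The stack of smooth curves of given genus is connected.
\end{proof}

\end{document}
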